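\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ot}{\tilde{O}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\live}{\operatorname{live}}
\newcommand{\rs}{\mathsf{r}}
\newcommand{\fs}{\mathsf{f}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Descend}{\textnormal{\textsc{Descend}}}
\newcommand{\Commit}{\textnormal{\textsc{Commit}}}
\newcommand{\Cand}{\textnormal{\textsc{Candidates}}}
\newcommand{\Local}{\textnormal{\textsc{Local}}}

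\title{Near-Linear Time for Small Multicuts and a Local Algorithm for Shadow Removal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Multicut asks whether given pairs of vertices in an undirected graph can all be separated by deleting $k$ vertices or edges. It has been known to be fixed-parameter tractable for fifteen years [Marx, Razgon STOC'11; Bousquet, Daligault, Thomass\'e STOC'11]. Many related problems have since been solved in linear time for fixed $k$. For Multicut, the best dependence on the input that we are aware of is still $\ot(mn)$ [Lokshtanov, Ramanujan, Saurabh SODA'18], where $n$ is the number of vertices and $m$ is the input size. Directed Multiway Cut and Directed Subset Feedback Vertex Set face the same quadratic barrier.

We give Monte Carlo algorithms that solve all three problems in $k^{O(k)}\cdot\ot(m)$ time. For Multicut and Directed Multiway Cut, this matches the best known dependence on $k$. For Directed Subset Feedback Vertex Set, it also improves that dependence, from $k^{O(k^2)}$ to $k^{O(k)}$.

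The barrier comes from \emph{shadow removal}, a step that runs flow computations from every vertex. We replace these computations by a \emph{local} algorithm started from random seeds at every scale, following the approach of Nanongkai, Saranurak and Yingchareonthawornchai to vertex connectivity. Our local algorithm pays only for the part of a cut's side that earlier calls have not explained. We show that polylogarithmically many rounds of sampling explain everything.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Graph separation problems have shaped much of parameterized complexity. We study three of them. In each, we are given a graph, a set of \emph{deletable} vertices and an integer $k$, and we look for a set $S$ of at most $k$ deletable vertices.
\begin{itemize}[noitemsep]
\item \emph{Multicut.} The graph is undirected and comes with a list of vertex pairs. The set $S$ must meet every path that joins a listed pair.
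\item \emph{Directed Multiway Cut.} The graph is directed and comes with a set of undeletable terminals. The set $S$ must meet every path from one terminal to another.
\item \emph{Directed Subset Feedback Vertex Set (Subset DFVS).} The graph is directed and some edges are \emph{special}. The set $S$ must meet every cycle that contains a special edge.
\end{itemize}
The number of pairs, terminals or special edges is unrestricted. The edge-deletion versions are obtained by subdividing every edge with a deletable vertex and making the original vertices undeletable. A special vertex is modelled by making its outgoing edges special. Throughout, $n$ is the number of vertices and $m$ is the total number of vertices, edges and pairs. The notation $\ot$ hides a factor $\log^c m$, where $c$ does not depend on $k$.

Multicut was shown to be fixed-parameter tractable in 2011 by Marx and Razgon \cite{MR14} and by Bousquet, Daligault and Thomass\'e \cite{BDT18}. The first of these papers introduced shadow removal. This technique then gave fixed-parameter algorithms for Directed Multiway Cut \cite{CHM13} and Subset DFVS \cite{CCHM15}. Recently, Chu et al.\ \cite{Chu26} improved the dependence on $k$ for all three problems (see Table~\ref{tab:compare}).

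A separate line of work asks for the best dependence on the input size. For fixed $k$, linear time is known for Almost 2-SAT and Odd Cycle Transversal \cite{IOY14,RS17}, for the undirected versions of Multiway Cut and Subset Feedback Vertex Set \cite{IYY18}, and for Directed Feedback Vertex Set \cite{LRS18}. In the last of these papers, Lokshtanov, Ramanujan and Saurabh also saved a factor of $n$ for Multicut and Subset DFVS. To our knowledge, however, no $f(k)\cdot o(n^2)$ bound was known for any of our three problems, even when $m=O(n)$.

The algorithms based on shadow removal share one obstacle. Given a vertex set $W$, the \emph{shadow} of a solution consists of the vertices that it cuts off from $W$. Shadow removal produces a random set that covers the shadow of some solution and avoids the solution itself. To do so, it examines the small separators between $v$ and $W$ \emph{for every vertex $v$}. Even one graph search per vertex costs $\Theta(mn)$ in total.

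\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
Reference & Multicut & Directed Multiway Cut & Subset DFVS\\
\hline\hline
\cite{BDT18} & $f(k)\,m^{O(1)}$ & -- & --\\ \hline
\cite{MR14} & $2^{O(k^3)}m^{O(1)}$ & -- & --\\ \hline
\cite{CHM13} & -- & $2^{2^{O(k)}}m^{O(1)}$ & --\\ \hline
\cite{CCHM15} & $k^{O(k^2)}m^{O(1)}$ & $2^{O(k^2)}m^{O(1)}$ & $2^{O(k^3)}m^{O(1)}$\\ \hline
\cite{LRS18} & $2^{O(k^3)}\,\ot(mn)$ & -- & saves a factor $n$\\ \hline
\cite{Chu26} & $k^{O(k)}m^{O(1)}$ & $k^{O(k)}m^{O(1)}$ & $k^{O(k^2)}m^{O(1)}$\\ \hline
\textbf{This paper} & $k^{O(k)}\,\ot(m)$ & $k^{O(k)}\,\ot(m)$ & $k^{O(k)}\,\ot(m)$\\ \hline
\end{tabular}
\caption{Time to find a solution of size at most $k$. The earlier algorithms have deterministic versions, while ours are Monte Carlo.}
\label{tab:compare}
\end{table}

\subsection{Our Results}

We solve all three problems in near-linear time for every fixed $k$.

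\begin{theorem}\label{thm:main}
Multicut, Directed Multiway Cut and Subset DFVS have randomized algorithms with running time $k^{O(k)}\cdot\ot(m)$. If a solution of size at most $k$ exists, the algorithms return one w.h.p.\footnote{With high probability (w.h.p.) means with probability at least $1-m^{-c}$, for any chosen constant $c$. For $k=1$, read $k^{O(k)}$ as a constant.} They never return a set that is not a solution.
\end{theorem}

The dependence on $m$ is optimal up to logarithmic factors, and the time remains $m^{1+o(1)}$ for all $k=o(\log m/\log\log m)$. For Subset DFVS, the theorem improves on the earlier bounds even if polynomial factors in $m$ are ignored. Its $k^{O(k)}$ dependence is of the same form as the best one known for ordinary Directed Feedback Vertex Set \cite{CLLOR08}, where every edge is special.

\subsection{The Key Technique}

Nanongkai, Saranurak and Yingchareonthawornchai \cite{NSY19} met a similar obstacle for vertex connectivity, where earlier algorithms computed the connectivity between one source and every other vertex. They gave a \emph{local} algorithm, which starts at a seed and finds a cut with a side of volume $\nu$ in time depending only on $\nu$ and $k$. About $m/\nu$ random seeds hit such a side. So expensive searches are needed at only a few seeds.

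We apply this idea to shadow removal. One cut is no longer enough: every vertex needs to know its own cuts, and they must be pushed as far toward $W$ as possible. We call such cuts \emph{far}. They are a variant of important separators \cite{Mar06}. In a directed graph, the regions that different vertices reach behind their far cuts can overlap heavily, and their total volume can be quadratic. We therefore let each local search build on the earlier ones.

\begin{theorem}[Local far cuts; informal version of Theorem~\ref{thm:local}]
Suppose that all far cuts of size less than $j\le k$ have been recorded. Let $F$ be a far cut of size $j$ that cuts off a seed $v$. Suppose that the vertices that $v$ reaches behind $F$, and that are not yet known to lie behind $F$, have volume at most $\nu$. In $k^{O(k)}\nu$ time, a local algorithm records $F$ at all these vertices with probability $k^{-O(k)}$.
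\end{theorem}

From this we obtain shadow removal in $k^{O(k)}m\log^3m$ time (Theorem~\ref{thm:shadow}).

Several ingredients come from earlier work. Our local flow step is the random path reversal of Forster et al.\ \cite{FNSYY20}, which builds on \cite{CHILP17}. Local search with sampling has also been used to list shredders \cite{HLPS24} and to compute edge-connected components of digraphs \cite{GKKPP26}. A success probability of $k^{-O(k)}$ for shadow removal was first obtained in \cite{Chu26}, and our descent procedure is a form of the hitting lemma for important separators of Korhonen and Lokshtanov \cite{KL23}. Our three applications follow the outlines of \cite{MR14,CHM13,CCHM15}, with their other expensive steps replaced. Further credits appear where the ideas are used.

\section{Overview}

\subsection{Shadow Removal}

We work with edge cuts toward a single sink $t$. Start from a vertex $u$ and take its farthest minimum cut. Pick an edge of this cut, add its head to the source, and repeat. The cut grows in every step, so the choices that keep its size at most $k$ form a tree with $k^{O(k)}$ nodes. We call it the \emph{push tree} of $u$.

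Suppose that we know all push trees. Color each edge red with probability about $1/k$. Let each vertex descend its tree, always pushing past the first edge that is not red, and put it in a set $Z$ if it arrives at an entirely red cut. If a far cut $F$ is red, then its whole shadow lands in $Z$. A vertex outside the shadow stays out of $Z$ if at most $k$ specific other edges are not red. Hence with probability $k^{-O(k)}$ the set $Z$ covers the shadow of $F$ and avoids the heads of $F$. It remains to compute all push trees quickly.

\subsection{Local Far Cuts}

We find the cuts in order of size. Fix a far cut $F$, and call a vertex \emph{certified} once its tree shows that it lies behind $F$.

\paragraph{Using earlier searches.}
Suppose that the uncertified region reachable from the seed has volume $\nu$. We explore about $k\nu$ edges and pick one at random. It probably lies outside this region. If it lies beyond $F$, then routing a unit of flow to it saturates an edge of $F$. Otherwise its tail is certified, and the tree of the tail supplies at most $k$ edges, one of which belongs to $F$. Either outcome is progress.

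\paragraph{Cuts that are not far.}
A local search cannot tell whether its cut is far, because a better cut may lie at a great distance. We therefore record cuts tentatively. Our overwriting rule lets a far cut replace any competitor, and never lets it be replaced.

\paragraph{The order of the searches.}
A search is cheap only after the region downstream of its seed has been certified, and we do not know a good order in advance. We simply repeat the sampling at all scales. In each round, the uncertified volume reachable from a typical uncertified vertex halves. A potential argument then bounds the number of rounds by $O(\log^2m)$ for fixed $k$.

\section{Preliminaries}

\subsection{Far Cuts}

Let $G=(V,E)$ be a directed graph, possibly with parallel edges. Fix a sink $t\in V$ and a total order on $E$. We write $\deg(v)$ for the out-degree of $v$, and $\vol(X)=\sum_{v\in X}\deg(v)$. The set of edges leaving $X$ is $\delta(X)$; its size is a submodular function of $X$. For $F\subseteq E$, let $R_F(u)$ be the set of vertices reachable from $u$ in $G-F$. The set of (out-)neighbors of $X$ outside $X$ is $N(X)$, and $N[X]=X\cup N(X)$.

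\begin{definition}[Shadow]
The \emph{shadow} $\sh(F)$ of an edge set $F$ is the set of vertices that cannot reach $t$ in $G-F$. If $Q\subseteq\sh(F)$, then $F$ is a \emph{$Q$-cut}. The minimum size of a $Q$-cut is $\lambda(Q)$, which is $\infty$ if $t\in Q$.
\end{definition}

\begin{definition}[Far cut]
An edge set $F$ is a \emph{far cut} if $F=\delta(X)$ for a set $X\not\ni t$ such that $|\delta(Y)|>|\delta(X)|$ whenever $X\subsetneq Y\subseteq V\setminus\{t\}$.
\end{definition}

Every edge set $F$ satisfies $\delta(\sh(F))\subseteq F$. For a far cut $F=\delta(X)$ as above, this gives $\sh(F)=X$. In particular, \emph{every edge of a far cut has its tail inside the shadow and its head outside it}.

\begin{lemma}\label{lem:far}
Let $Q\subseteq V\setminus\{t\}$.
\begin{enumerate}[noitemsep,label=(\roman*)]
\item If $F$ is a far $Q$-cut and $F'$ is a minimum $Q$-cut, then $\sh(F')\subseteq\sh(F)$.
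\item Exactly one minimum $Q$-cut is far. We denote it by $C(Q)$.
\item If $e\in C(Q)$, then $\lambda(Q\cup\{\head(e)\})>\lambda(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $X=\sh(F)$ and $Y=\sh(F')$. We have $|\delta(Y)|=\lambda(Q)\le|\delta(X\cap Y)|$. Submodularity gives $|\delta(X\cup Y)|\le|\delta(X)|$, so $Y\subseteq X$. For (ii), take an inclusion-maximal set $X$ with $Q\subseteq X\not\ni t$ and $|\delta(X)|=\lambda(Q)$. Then $\delta(X)$ is far, and uniqueness follows from (i). For (iii), note that by (i) no minimum $Q$-cut has $\head(e)$ in its shadow.
\end{proof}

\subsection{Push Trees}

\begin{definition}[$j$-forest]
Let $1\le j\le k+1$. A \emph{$j$-forest} has one \emph{push tree} for each vertex $u$. The nodes of this tree are vertex sets, and its root is $\{u\}$.
\begin{itemize}[noitemsep]
\item A node $Q$ with $\lambda(Q)<j$ is \emph{closed}. It stores $C(Q)$ and has a child $Q\cup\{\head(e)\}$ for each $e\in C(Q)$.
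\item A node $Q$ with $\lambda(Q)\ge j$ is \emph{open}. It is a leaf, and it stores either nothing or a $Q$-cut of size $j$. Such a cut is necessarily a minimum $Q$-cut.
\end{itemize}
The forest is \emph{clean} if its open nodes store nothing. For $j=k+1$ we only use the clean forest.
\end{definition}

By Lemma~\ref{lem:far}(iii), $\lambda$ strictly increases from a node to its children. So each tree has depth at most $k$ and has $k^{O(k)}$ nodes, each with at most $k+1$ vertices.

\begin{definition}[Descent]
For a vertex $u$ and an edge set $A$, the procedure $\Descend(u,A)$ starts at the root of the tree of $u$ and repeats the following. If the current node stores nothing, it \emph{rejects}. If the stored cut is contained in $A$, it \emph{accepts}. Otherwise it \emph{names} the first edge $e$ of the stored cut that is not in $A$. It then moves to the child for $e$ if the node is closed, and rejects if the node is open. We say that $A$ \emph{certifies} $u$ if the procedure accepts.
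\end{definition}

A descent names at most $k$ edges and takes $k^{O(1)}$ time. If $A$ certifies $u$, then $u\in\sh(A)$.

\begin{lemma}\label{lem:descent}
Let $u$ be a vertex and let $F$ be a far cut.
\begin{enumerate}[noitemsep,label=(\alph*)]
\item If $A\subseteq A'$ and $\Descend(u,A)$ names no edge of $A'$, then $\Descend(u,A')$ has the same outcome as $\Descend(u,A)$.
\item If $u\in\sh(F)$ and $F\subseteq A$, then every node visited by $\Descend(u,A)$ is contained in $\sh(F)$.
\item Let $Q\subseteq\sh(F)$ be a node of the tree of $u$. Then $Q\subseteq R_F(u)$. Moreover, for every minimum $Q$-cut $F'$, the heads of the edges in $F'\setminus F$ lie in $R_F(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) At each node visited, the first edge outside $A$, if there is one, is also the first edge outside $A'$.

(b) Let $Q\subseteq\sh(F)$ be closed and let $e\in C(Q)$ be the edge named there. Its tail lies in $\sh(C(Q))\subseteq\sh(F)$ by Lemma~\ref{lem:far}(i). Since $e\notin F$, so does its head.

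(c) We first derive the second statement from the first. Let $e\in F'\setminus F$. By minimality of $F'$, some path in $G-F'$ leads from $Q$ to the tail of $e$. This path lies in $\sh(F')\subseteq\sh(F)$, so it uses no edge of $F$. Hence $\head(e)\in R_F(u)$. The first statement now follows by induction on the depth. Indeed, if a child $Q\cup\{\head(e)\}$ is contained in $\sh(F)$, then $e\in C(Q)\setminus F$.
\end{proof}

\subsection{Known Algorithms}

The following results are used only in Section~\ref{sec:apps}.

\begin{theorem}[Important separators \cite{Mar06,CLL09}; see Chapter 8 of \cite{Book}]\label{thm:imp}
Given a directed graph with undeletable vertices $s$ and $t$, we can list in $2^{O(k)}m$ time at most $4^k$ sets of at most $k$ deletable vertices, each separating $s$ from $t$, with the following property. For every set $S$ of at most $k$ deletable vertices separating $s$ from $t$, some listed set $S'$ has $|S'|\le|S|$, and every vertex reachable from $s$ in $G-S$ is reachable from $s$ in $G-S'$.
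\end{theorem}

Consider an undirected graph with pairwise nonadjacent terminals. A \emph{multiway cut} is a set of non-terminals that meets every path between distinct terminals. The \emph{multiway cut LP} assigns weights $x_v\ge0$ to the non-terminals so that every such path has weight at least $1$, and minimizes the total weight.

\begin{theorem}[\cite{GVY04,IYY18}]\label{thm:mwc}
The multiway cut LP has a half-integral optimal solution. In $k^{O(1)}m$ time we can find one or conclude that the optimum exceeds $k$. In $2^{O(k)}m$ time we can find a multiway cut of size at most $k$, if one exists.
\end{theorem}

\begin{theorem}[Almost 2-SAT \cite{IOY14,RS17}]\label{thm:2sat}
Given a 2-CNF formula of size $m$, possibly with repeated clauses, in $2^{O(k)}m$ time we can find at most $k$ clauses whose removal makes it satisfiable, if such clauses exist.
\end{theorem}

\section{Local Far Cuts}

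Fix $1\le j\le k$ and a $j$-forest that is initially clean. For an edge set $F$, let $U_F(v)$ be the set of vertices in $R_F(v)$ that $F$ does not currently certify.

\begin{theorem}\label{thm:local}
There is a randomized procedure $\Local(v,\nu)$ that takes a vertex $v$ and a positive integer $\nu$, and updates the open nodes of the $j$-forest in $k^{O(k)}\nu$ time. Throughout any sequence of calls, every far cut $F$ of size $j$ satisfies the following.
\begin{enumerate}[noitemsep,label=(\Roman*)]
\item A vertex certified by $F$ remains certified by $F$.
\item If $F$ certifies $u$, then $F$ certifies every vertex of $R_F(u)$, and every open node $Q\subseteq\sh(F)$ in the tree of $u$ stores $F$.
\item If $v\in\sh(F)$ and $\vol(U_F(v))\le\nu$, then $\Local(v,\nu)$ ends with $U_F(v)=\emptyset$ with probability at least $p=k^{-O(k)}$.
\end{enumerate}
\end{theorem}

The procedure guesses a cut one edge at a time and then records it. Section~\ref{sec:commit} describes the recording and proves (I) and (II). Section~\ref{sec:cand} describes the guessing.

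\subsection{Recording a Cut}\label{sec:commit}

Let $F'$ be any set of $j$ edges. The procedure $\Commit(v,F',\nu)$ is the only one that modifies the forest.
\begin{enumerate}
\item Search from $v$ in $G-F'$, visiting only vertices that $F'$ does not certify. Abort if the search reaches $t$ or scans more than $\nu$ edges. Otherwise let $U$ be the set of visited vertices, which is empty if $F'$ certifies $v$. Call a vertex \emph{safe} if it is in $U$ or was certified by $F'$ at the start of the call.
\item For each $u\in U$ and each open node $Q$ in the tree of $u$, store $F'$ at $Q$ if both of the following hold:
\begin{itemize}[noitemsep]
\item all vertices of $Q$ are safe;
\item if $Q$ currently stores a cut $F''$, then the heads of all edges in $F''\setminus F'$ are safe.
\end{itemize}
\end{enumerate}
This takes $k^{O(k)}\nu$ time. All safe vertices lie in $\sh(F')$. So $F'$ is stored at $Q$ only if it is a $Q$-cut, and we still have a $j$-forest.

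\begin{lemma}\label{lem:commit}
Let $F$ be a far cut of size $j$. Properties (I) and (II) hold under any sequence of calls to $\Commit$. If $v\in\sh(F)$ and $\vol(U_F(v))\le\nu$, then $\Commit(v,F,\nu)$ ends with $U_F(v)=\emptyset$.
\end{lemma}
\begin{proof}
We first show that $F$ is never replaced. Suppose that a node $Q$ stores $F$ and that $F'$ is written there. Then $F'$ is a minimum $Q$-cut, so $\sh(F')\subseteq\sh(F)$ by Lemma~\ref{lem:far}(i). Thus no edge of $F$ has a safe head. The second test forces $F\subseteq F'$, that is, $F'=F$.

The nodes visited by $\Descend(u,F)$ depend only on the closed nodes. If this descent reaches an open node, it accepts exactly when that node stores $F$. This proves (I). It also shows that a call with $F'\ne F$ cannot affect (II).

Next we check (II) for the clean forest. If $F$ certifies $u$, then $u\in\sh(F^-)$ for some $F^-\subseteq F$ with $|F^-|<j$. Hence $R_F(u)\subseteq\sh(F^-)$. Let $w\in R_F(u)$. By Lemma~\ref{lem:descent}(c), every node $Q\subseteq\sh(F)$ in the tree of $w$ is contained in $R_F(w)\subseteq\sh(F^-)$, so it is closed. By Lemma~\ref{lem:descent}(b), $\Descend(w,F)$ visits only closed nodes, so it accepts. Taking $w=u$ shows that the second part of (II) holds vacuously.

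Finally, consider a call with $F'=F$. By (II), a path in $G-F$ from $v$ to an uncertified vertex contains no certified vertex. So the search explores exactly $U_F(v)$, and it does not abort if $v\in\sh(F)$ and $\vol(U_F(v))\le\nu$. Suppose that it does not abort. Then all of $R_F(v)$ is safe. Let $u\in U$, and let $Q\subseteq\sh(F)$ be an open node in its tree. By Lemma~\ref{lem:descent}(c), both tests concern only vertices of $R_F(u)\subseteq R_F(v)$. So $F$ is stored at $Q$. By Lemma~\ref{lem:descent}(b), $F$ now certifies $u$. Thus $U_F(v)$ becomes empty. No other trees change, so (II) is preserved.
\end{proof}

\subsection{Finding One More Edge in Local Time}\label{sec:cand}

Let $Q\not\ni t$ be an open node and let $A$ be a set of fewer than $j$ edges, which we think of as the known part of $F$. Put $r=j-|A|$ and $\beta=2(k+1)\nu$. Let $H$ be obtained from $G-A$ by deleting all outgoing edges of the vertices that $A$ certifies. We access $H$ implicitly, running one descent at each vertex that we visit.

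The procedure $\Cand(Q,A,\nu)$ works in a graph $H'$, initially equal to $H$, in which it reverses some edges.
\begin{enumerate}
\item For $i=1,\dots,r$, search from $Q$ in $H'$ until $t$ is reached or $\beta$ edges have been scanned. In the first case let $z_i=t$. In the second case let $z_i$ be the tail in $H'$ of a uniformly random scanned edge. Reverse the path of the search forest from $Q$ to $z_i$.
\item Search once more from $Q$ in $H'$. Whenever the search gets stuck with visited set $P$, choose an edge $e\in\delta_H(P)$ and continue from $\head(e)$. We call this a \emph{jump} along $e$. Stop when $t$ is reached or $\beta$ edges have been scanned, and choose $z_{r+1}$ as in Step 1.
\item Return the edge of the last jump, if any, and all edges named by $\Descend(z_i,A)$ for $1\le i\le r+1$.
\end{enumerate}

We use two facts about a set $P$ with $Q\subseteq P\not\ni t$. First, reversing a path from $Q$ to $z_i$ decreases $|\delta_{H'}(P)|$ by one if $z_i\notin P$, and does not change it otherwise. Second, a path to $t$ in $G-A$ contains no vertex certified by $A$, so it is a path in $H$. Consequently, if a search gets stuck with visited set $P$ after $i$ reversals, then
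\begin{equation}\label{eq:stuck}
A\cup\delta_H(P)\text{ is a $P$-cut of size at most }|A|+i.
\end{equation}
Since $\lambda(Q)\ge j$, the searches of Step 1 never get stuck, and in Step 2 the set $\delta_H(P)$ is never empty.

The procedure takes $k^{O(1)}\nu$ time. Indeed, it reverses at most $r\beta$ edges, and every jump is along one of them. To find the jumps, we put a reversed edge in a queue when its tail in $H$ is visited, and discard it if its head has been visited by the time it is removed. The output has at most $k^2+k+1$ edges, none of them in $A$.

\begin{lemma}\label{lem:cand}
Let $F$ be a far cut of size $j$, let $A\subsetneq F$, and let $Q\subseteq\sh(F)$ be an open node in the tree of $v$. If $\vol(U_F(v))\le\nu$, then with probability at least $1/2$ the output of $\Cand(Q,A,\nu)$ contains an edge of $F\setminus A$.
\end{lemma}
\begin{proof}
Let $X=R_F(v)$ and $U=U_F(v)$. By Lemma~\ref{lem:descent}(c), $Q\subseteq X$. Also $t\notin X$ and $\delta_H(X)\subseteq F\setminus A$.

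The $i$-th reversal can increase the out-degree only of $z_i$. So, as long as no $z_i$ has fallen in $U$, at most $\nu$ edges of $H'$ have their tail in $U$. Hence with probability at least $1-(r+1)\nu/\beta\ge1/2$, no $z_i$ lies in $U$. We assume this event.

Suppose that some $z_i$ lies in $X$. Then $F$ certifies $z_i$. The vertices certified by $A$ have out-degree zero in $H$, so by induction they are never chosen and keep out-degree zero in $H'$. Thus $A$ does not certify $z_i$. By Lemma~\ref{lem:descent}(a), $\Descend(z_i,A)$ names an edge of $F\setminus A$.

Now suppose that no $z_i$ lies in $X$. Since $|\delta_H(X)|\le r$, no edge of $H'$ leaves $X$ after Step 1. The search of Step 2 does leave $X$, because it visits $z_{r+1}$. So it first leaves $X$ by a jump along an edge $e\in\delta_H(X)\subseteq F\setminus A$. We claim that this is the last jump. Otherwise the search later gets stuck with a visited set $P\ni\head(e)$. By \eqref{eq:stuck}, $P$ lies in the shadow of a $Q$-cut of size at most $j$, which is a minimum $Q$-cut. Lemma~\ref{lem:far}(i) gives $\head(e)\in\sh(F)$, contradicting $e\in F$.
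\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

The procedure $\Local(v,\nu)$ picks a uniformly random open node $Q\not\ni t$ in the tree of $v$ and sets $A=\emptyset$. It then repeats the following $j$ times: run $\Cand(Q,A,\nu)$ and add a uniformly random edge of the output to $A$. Finally, it calls $\Commit(v,A,\nu)$. It stops early if there is no node or no edge to pick.

The running time is $k^{O(k)}\nu$, and Lemma~\ref{lem:commit} gives (I) and (II). For (III), if $F$ certifies $v$, then $U_F(v)=\emptyset$ by (II). Otherwise $\Descend(v,F)$ ends at an open node, which is contained in $\sh(F)$ by Lemma~\ref{lem:descent}(b). We pick this node with probability $k^{-O(k)}$. By Lemma~\ref{lem:cand}, we then obtain $A=F$ with probability at least $(2(k^2+k+1))^{-k}$. In that case Lemma~\ref{lem:commit} gives $U_F(v)=\emptyset$. \qed

\section{Shadow Removal via Local Far Cuts}

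\begin{theorem}[All push trees]\label{thm:forest}
The clean $(k+1)$-forest of a directed graph can be computed w.h.p.\ in $k^{O(k)}m\log^3m$ time.
\end{theorem}

We state shadow removal for vertex deletion. Let $W$ be a set of undeletable vertices in a directed graph $G$. For a vertex set $S$, let $\rs(S)$ be the set of vertices $v$ such that every path from $v$ to $W$ meets $S$. Define $\fs(S)$ in the same way for paths from $W$ to $v$. Both sets contain $S$. The remaining vertices form the set
\[
\live(S)=V\setminus(\rs(S)\cup\fs(S))
\]
of vertices that lie on a walk from $W$ to $W$ in $G-S$.

\begin{theorem}[Shadow removal]\label{thm:shadow}
In $k^{O(k)}m\log^3m$ time we can sample a set $Z\subseteq V\setminus W$ with the following property. For every set $S$ of at most $k$ deletable vertices, there is a set $S'$ of deletable vertices with $|S'|\le|S|$ and $S\subseteq\rs(S')$ such that
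\[
\Pr\big[\,Z\cap S'=\emptyset\ \text{ and }\ \rs(S')\setminus S'\subseteq Z\,\big]\ \ge\ \tfrac12\,(3(k+1))^{-k}.
\]
\end{theorem}

The condition $S\subseteq\rs(S')$ says that \emph{every walk that ends in $W$ and avoids $S'$ also avoids $S$}. It implies $\rs(S)\subseteq\rs(S')$ and $\live(S')\subseteq\live(S)$.

\begin{corollary}[Two-sided version]\label{cor:shadow}
In $k^{O(k)}m\log^3m$ time we can sample a set $Z\subseteq V\setminus W$ with the following property. For every set $S$ of at most $k$ deletable vertices, with probability $k^{-O(k)}$ there is a set $S^*$ of at most $|S|$ deletable vertices such that $S^*\cap Z=\emptyset$ and
\[
V\setminus(Z\cup S^*)\ \subseteq\ \live(S^*)\ \subseteq\ \live(S).
\]
\end{corollary}

\subsection{Algorithm}

In the clean $1$-forest, the root $\{u\}$ is closed exactly when $u$ cannot reach $t$, and it then stores the empty cut. One graph search computes this forest. For $j=1,\dots,k$, stage $j$ turns the clean $j$-forest into the clean $(j+1)$-forest as follows. Let $p$ be as in Theorem~\ref{thm:local}.
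\begin{enumerate}
\item Perform $\Theta(k^2\log^2m)$ \emph{rounds}. In a round, for each power of two $\nu$ with $1\le\nu<2m$, repeat $\lceil 4m/(p\nu)\rceil$ times: pick a uniformly random edge, and call $\Local(v,\nu)$ on its tail $v$.
\item Close every open node that stores a cut, and create its children as open nodes.
\end{enumerate}

\subsection{Correctness}

\begin{lemma}\label{lem:rounds}
Suppose that stage $j$ starts with the clean $j$-forest, and let $F$ be a far cut of size $j$. After Step 1, $F$ certifies every vertex of $\sh(F)$ with probability at least $1-m^{-ck^2}$, for any chosen constant $c$.
\end{lemma}
\begin{proof}
Consider the start of a round. Let $\cU$ be the set of vertices of $\sh(F)$ that $F$ does not certify. Each of them can reach $t$ in $G$, since otherwise its root would store the empty cut. So each has positive out-degree. For $v,w\in\cU$ define
\[
\mu(v)=\vol(U_F(v)),\qquad
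\sigma(w)=\sum_{v\in\cU:\ w\in R_F(v)}\frac{\deg(v)}{\mu(v)},\qquad
\Psi=\sum_{v\in\cU}\deg(v)\log_2(2\mu(v)).
\]
Primes denote the values at the end of the round. By Theorem~\ref{thm:local}(I), the sets $\cU$ and $U_F(v)$ only shrink.

Fix $w\in\cU$. Let $V_\nu$ be the set of $v\in\cU$ with $w\in R_F(v)$ and $\nu/2<\mu(v)\le\nu$. By Theorem~\ref{thm:local}(III), each trial at scale $\nu$ leaves $w$ certified with probability at least $p\vol(V_\nu)/m$, whatever happened earlier in the round. Therefore
\[
\Pr[w\in\cU']\ \le\ \exp\Big(-\sum_\nu \frac{4\vol(V_\nu)}{\nu}\Big)\ \le\ \exp(-2\sigma(w)).
\]
Exchanging the order of summation and using $x\exp(-2x)\le1/4$, we get
\[
\mathbb{E}\Big[\sum_{v\in\cU}\deg(v)\frac{\mu'(v)}{\mu(v)}\Big]
=\mathbb{E}\Big[\sum_{w\in\cU'}\deg(w)\,\sigma(w)\Big]
\le\frac{\vol(\cU)}{4}.
\]
So the vertices $v\in\cU$ with $\mu'(v)>\mu(v)/2$ have expected volume at most $\vol(\cU)/2$. For every other $v\in\cU$, the term of $v$ in $\Psi$ drops by at least $\deg(v)$; this includes the case that $v$ leaves $\cU$. No term increases. Hence
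\[
\mathbb{E}[\Psi']\ \le\ \Psi-\frac{\vol(\cU)}2\ \le\ \Big(1-\frac1{2\log_2(2m)}\Big)\Psi .
\]
Initially $\Psi\le m\log_2(2m)$, and $\Psi\ge1$ whenever $\cU\ne\emptyset$. Markov's inequality completes the proof.
\end{proof}

Apply Lemma~\ref{lem:rounds} to $C(Q)$ for each of the at most $k^{O(k)}n$ open nodes $Q$ with $\lambda(Q)=j$. By a union bound and Theorem~\ref{thm:local}(II), w.h.p.\ each such node stores $C(Q)$ after Step 1. An open node with $\lambda(Q)>j$ cannot store anything. By Lemma~\ref{lem:far}(iii), the new children have $\lambda>j$. So Step 2 produces the clean $(j+1)$-forest.

\subsection{Running Time}

One scale of one round makes $O(m/(p\nu))$ calls that cost $k^{O(k)}\nu$ each, for a total of $k^{O(k)}m$. There are $O(\log m)$ scales, $O(k^2\log^2m)$ rounds and $k$ stages. To cover the unlikely event that a stage errs, we stop if a step is undefined or the time bound is exceeded. This proves Theorem~\ref{thm:forest}.

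\subsection{Proof of Theorem~\ref{thm:shadow} and Corollary~\ref{cor:shadow}}\label{sec:split}

\begin{proof}[Proof of Theorem~\ref{thm:shadow}]
Build the \emph{split graph}, which has two vertices $v^-,v^+$ for each $v\in V$ and a new sink $t$. A deletable vertex $v$ gives a single edge $(v^-,v^+)$. All other edges have $k+1$ parallel copies. They are $(v^-,v^+)$ for undeletable $v$, $(u^+,v^-)$ for $(u,v)\in E$, and $(w^+,t)$ for $w\in W$.

Compute the clean $(k+1)$-forest of the split graph by Theorem~\ref{thm:forest}. It is correct with probability at least $1/2$, which we assume. Let $A$ contain each edge independently with probability $1/(k+1)$. Output
\[
Z=\{v\in V\setminus W : A\text{ certifies }v^+\}.
\]

Given $S$, let $F=C(\{v^-:v\in S\})$. Then $|F|\le|S|\le k$, so $F$ contains none of the parallel edges. Thus $F=\{(v^-,v^+):v\in S'\}$ for a set $S'$ of deletable vertices, and $S\subseteq\rs(S')$. Let $B$ be the set of edges named by the descents $\Descend(v^+,F)$ for $v\in S'$. We have $|B|\le k^2$ and $B\cap F=\emptyset$. The probability that $F\subseteq A$ and $B\cap A=\emptyset$ is at least
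\[
(k+1)^{-k}\Big(1-\frac1{k+1}\Big)^{k^2}\ \ge\ (3(k+1))^{-k}.
\]
Assume this event. If $v\in\rs(S')\setminus S'$, then $v\notin W$ and $v^+\in\sh(F)$. By Lemma~\ref{lem:descent}(b), every node visited by $\Descend(v^+,A)$ lies in $\sh(F)$, and is therefore closed. So the descent accepts and $v\in Z$. If $v\in S'$, then $v^+\notin\sh(F)$, so $F$ does not certify $v^+$. By Lemma~\ref{lem:descent}(a), neither does $A$. Thus $v\notin Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shadow}]
We use the two-phase argument of \cite{CHM13}. Sample $Z_1$ by Theorem~\ref{thm:shadow}. Make $Z_1$ undeletable, reverse all edges, and sample $Z_2$ in the same way. Output $Z=Z_1\cup Z_2$.

Among the sets $S_0$ of at most $|S|$ deletable vertices with $\live(S_0)\subseteq\live(S)$, choose one with $\live(S_0)$ inclusion-minimal. Let $S_1$ be the set that the first application provides for $S_0$. If that application succeeds, then $S_1$ is still deletable in the second one, which provides a set $S^*$ for it. Both succeed with probability $k^{-O(k)}$. In that case $S^*\cap Z=\emptyset$, and $\live(S^*)=\live(S_1)=\live(S_0)$ by minimality. A vertex outside $\live(S_1)$ lies in $\rs(S_1)\setminus S_1\subseteq Z_1$ or in $\fs(S_1)\subseteq\fs(S^*)\subseteq Z_2\cup S^*$.
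\end{proof}

\section{Separation Problems via Shadow Removal}\label{sec:apps}

We now prove Theorem~\ref{thm:main}. A \emph{trial} for a problem is an algorithm that runs in $k^{O(k)}\ot(m)$ time and, if a solution of size at most $k$ exists, finds one with probability $k^{-O(k)}$. A proposed solution can be checked in linear time. So $k^{O(k)}\log m$ independent trials solve the problem w.h.p. To \emph{guess} an object means to choose it uniformly at random.

\subsection{Directed Multiway Cut}

\begin{lemma}\label{lem:dmc}
Directed Multiway Cut has a trial.
\end{lemma}
\begin{proof}
Apply Corollary~\ref{cor:shadow}, with $W$ the set of terminals. Following \cite{CHM13}, let $H$ be the undirected graph on $V\setminus Z$ in which $u$ and $v$ are adjacent if $G$ has a path from one to the other with all internal vertices in $Z$. Every multiway cut of $H$ meets all paths between distinct terminals of $G$.

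Conversely, suppose that the corollary succeeds for a solution $S$. Then $S^*$ is a solution, because $\live(S^*)\subseteq\live(S)$. In $G-S^*$, each vertex of $H-S^*$ reaches a terminal and is reached from a terminal. All these terminals must coincide, so the vertex belongs to a unique terminal. Since $S^*\cap Z=\emptyset$, adjacent vertices of $H-S^*$ belong to the same terminal. So $S^*$ is a multiway cut of $H$.

The graph $H$ may be dense, so we sparsify it without building it. For any $Y\subseteq V\setminus Z$, a graph search finds a spanning forest of $H[Y]$ in $O(m)$ time. To process $u\in Y$, search forward from $u$ through $Z$, skipping the vertices of $Z$ seen by earlier forward searches. Then do the same backward. Every neighbor of $u$ in $H[Y]$ that is missed by skipping has already been discovered.

We use vertex sampling as in \cite{DK11}. Take $\Theta(k^3\log m)$ sets $Y$, each containing every vertex of $H$ independently with probability $1/(k+1)$. Let $H'$ be the graph on $V\setminus Z$ formed by the union of their spanning forests. Fix an edge $uv$ of $H$ and a set $X$ of at most $k$ other vertices. A sample contains $u$ and $v$ and misses $X$ with probability at least $1/(3(k+1)^2)$. If so, $u$ and $v$ are connected in $H'-X$. By a union bound, w.h.p.\ the graphs $H-X$ and $H'-X$ have the same components for all $X$ with $|X|\le k$. Replace every undeletable non-terminal of $H'$ by $k+1$ twins, and apply Theorem~\ref{thm:mwc}.
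\end{proof}

\subsection{Compression in Random Order}

For Multicut, a \emph{constraint} is a pair, and $S$ satisfies it if $S$ meets every path joining the pair. For Subset DFVS, a constraint is a special edge, and $S$ satisfies it if $S$ meets every cycle through the edge. In the \emph{compression version} of either problem, we are also given a set $W$ of at most $k+1$ vertices, not necessarily deletable, that satisfies all constraints.

Standard iterative compression solves a linear number of such instances. A random order reduces this number, for the same reason as in sampling algorithms for linear programming \cite{Cla95}.

\begin{lemma}\label{lem:compress}
Multicut and Subset DFVS reduce to an expected $O(k\log^2m)$ instances of their compression versions, with $O(m)$ additional time per instance.
\end{lemma}
\begin{proof}
Put the $q$ constraints in random order and start with $S=\emptyset$. While $S$ violates a constraint, find the first violated one, say the $i$-th. This takes $O(m)$ time, using the connected or strongly connected components of $G-S$. Let $W$ consist of $S$ and one vertex of that pair or edge. Solve the compression version for the first $i$ constraints, and replace $S$ by the result. If it has no solution, neither does the original instance.

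A fixed set that violates $y$ constraints satisfies the first $i$ with probability at most $\exp(-yi/q)$. There are at most $(n+1)^k$ sets of size at most $k$. So for some $a=O(k\log m)$ and each $i\ge1$, the following holds with probability at least $1-1/q$: every such set that satisfies the first $i$ constraints violates at most $aq/i$ constraints. This event, and the solution held after the first $i$ constraints, do not depend on the order of the other constraints. So constraint $i+1$ causes a compression with probability at most
\[
\frac{aq}{i(q-i)}+\frac1q=\frac ai+\frac a{q-i}+\frac1q .
\]
Summing over $1\le i<q$ gives $O(k\log^2m)$.
\end{proof}

In both compression versions, we first guess which vertices of $W$ belong to a solution. We delete them, reduce the budget, and make the rest of $W$ undeletable. The guess is right with probability at least $2^{-k-1}$. If no vertex of $W$ remains, or the budget is zero, the instance is trivial. So below we assume that $W$ is nonempty and undeletable, and that $k\ge1$.

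\subsection{Multicut}

\begin{lemma}\label{lem:multicut}
The compression version of Multicut has a trial.
\end{lemma}

As in \cite{MR14}, we remove the shadow, restrict each vertex to two possible components, and finish with Almost 2-SAT. We allow pairs $(v,v)$, which can be satisfied only by deleting $v$.

\paragraph{Removing the shadow.}
Apply Corollary~\ref{cor:shadow} with every edge directed both ways, and suppose that it succeeds for a solution $S$. Every path joining a pair meets $W$. If such a path avoided $S^*$, it would lie in $\live(S^*)\subseteq\live(S)$ and avoid $S$. So $S^*$ is a solution. We rename it $S$ and make $Z$ undeletable.

Let $K$ be a component of $G[Z]$. If $|N(K)|>k$, then $K$ has a neighbor outside $Z\cup S$. So $K$ is connected to $W$ in $G-S$, and we keep it. If $|N(K)|\le k$, we remove $K$ and turn $N(K)$ into a clique. Put $\phi(v)=N(K)$ if $v$ lies in a removed component $K$, and $\phi(v)=\{v\}$ otherwise. Replace each pair $(u,v)$ by the pairs in $\phi(u)\times\phi(v)$. No pair has both vertices in the same component $K$, because $K\cap W=\emptyset$. Hence the solutions disjoint from $Z$ do not change. The instance grows by a factor $O(k^2)$.

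Now every component of $G-S$ meets $W$. Guess the partition of $W$ into these components, which is right with probability $k^{-O(k)}$. Identify each part into one undeletable vertex, called a \emph{terminal}. Then each component of $G-S$ contains exactly one terminal $w$, and we denote it by $C_w$.

We will use two further operations on a non-terminal $v$. \emph{Deleting} $v$ puts it into the output, drops its pairs and reduces the budget. It is \emph{correct} if $v\in S$, and we then remove $v$ from $S$. \emph{Merging} $v$ into a terminal $w$ identifies the two vertices. It is correct if $v\in C_w$. Every non-terminal has a correct operation, and correct operations preserve the situation above. A solution of the new instance, together with the deleted vertices, solves the old one.

\paragraph{Two components per vertex.}
In this step we treat all non-terminals as deletable. Let $\lambda_w$ be the minimum number of non-terminals that separate the terminal $w$ from the other terminals. Take the far minimum cut for $w$ in the split graph of Section~\ref{sec:split}, with the other terminals joined to the sink. Let $P_w$ be the component of $w$ after the corresponding vertices are removed. Then $N(P_w)$ is this separator, and by Lemma~\ref{lem:far}(iii), merging any vertex of $N(P_w)$ into $w$ increases $\lambda_w$.

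Let $\tau$ be the optimum of the multiway cut LP. Since $S$ is a multiway cut, we have $\lambda_w\le k$ and $\tau\le k$; the trial gives up if these bounds fail. Augmenting paths and Theorem~\ref{thm:mwc} give all sets $P_w$ and a half-integral optimal solution $x^*$ in $k^{O(1)}m$ time.

The next claim is a vertex version of a known property of isolating cuts (see \cite{HHS24}).

\begin{claim}\label{cl:two}
No vertex lies in three of the sets $P_w$.
\end{claim}
\begin{proof}
Consider three of them, $P_1,P_2,P_3$, and let $P_i'=P_i\setminus\bigcup_{l\ne i}N[P_l]$. The set $P_i'$ contains the $i$-th terminal, and $N[P_i']$ contains no other terminal. So $|N(P_i')|\ge|N(P_i)|$. For a vertex $u$, let $a(u)$ count the indices $i$ with $u\in N(P_i)$, and let $a'(u)$ count those with $u\in N(P_i')$. Thus $\sum_ua'(u)\ge\sum_ua(u)$.

If $u\in N(P_i')$, then $u\in N[P_i]$ and $u\notin P_l$ for $l\ne i$. So if $u$ lies in none of the three sets, then $a'(u)\le a(u)$. If $u$ lies in at least two of them, then $a'(u)=0$. If $u$ lies only in $P_i$, then $a'(u)\le1$, and equality forces $u\in P_i\setminus P_i'$ and hence $a(u)\ge1$. In all cases $a'(u)\le a(u)$.

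Suppose that $I=P_1\cap P_2\cap P_3$ is nonempty. The set $P_1$ is connected and its terminal is not in $I$. So some $u\in P_1\setminus I$ has a neighbor in $I$, and $u\in N[P_2]\cap N[P_3]$. If $u$ lies only in $P_1$, then $a(u)=2>a'(u)$. Otherwise $a(u)=1>0=a'(u)$. This contradicts the inequality between the sums.
\end{proof}

We want to reach a state in which $C_w\subseteq P_w$ for all $w$. To bound the number of operations by $O(k)$, we measure progress by $\tau$, in the manner of \cite{CPPW13}. Call a non-terminal \emph{forced} if it has weight $1$ in every optimal LP solution.

\begin{claim}\label{cl:lp}
We have $\sum_w\lambda_w\ge2\tau$, with equality if no vertex is forced.
\end{claim}
\begin{proof}
Half the sum of the indicator vectors of the sets $N(P_w)$ is feasible for the LP. This gives the inequality.

Suppose that no vertex is forced. Optimal solutions have all weights at most $1$, so averaging gives an optimal $x$ with all weights less than $1$. Terminals have weight $0$. Let $f$ be an optimal dual solution, that is, a fractional packing of paths between distinct terminals with total value $\tau$. By complementary slackness, each path in the support of $f$ has weight exactly $1$, and each vertex of positive weight carries exactly one unit of $f$.

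Let $B_w$ be the set of vertices joined to $w$ by a path of weight $0$. The set $N(B_w)$ separates $w$ from the other terminals, and its vertices have positive weight. Let $\pi$ be a path in the support of $f$ through some $u\in N(B_w)$. For each end $w'\ne w$ of $\pi$, the subpath from $u$ to $w'$ has weight at least $1$, by feasibility of $x$. If both ends differed from $w$, we would get $1+x_u\ge2$, which is false. So $w$ is an end of $\pi$, and $u$ is the first vertex of positive weight from that end. Therefore each $\pi$ occurs for at most two pairs $(w,u)$, and
\[
\sum_w\lambda_w\ \le\ \sum_w|N(B_w)|\ =\ \sum_w\ \sum_{u\in N(B_w)}\ \sum_{\pi\ni u}f(\pi)\ \le\ 2\tau.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:ops}
There is a sequence of at most $8k$ correct operations after which $C_w\subseteq P_w$ for all $w$. Each operation acts on a vertex in the current support of $x^*$ or in a current set $N(P_w)$.
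\end{claim}
\begin{proof}
The potential $2|S|-\tau$ is a multiple of $1/2$ between $0$ and $2k$. A correct deletion lowers $|S|$ by one and $\tau$ by at most one, so it lowers the potential. A merge does not decrease $\tau$ or any $\lambda_w$. Merging a forced vertex $u$ increases $\tau$, because an LP solution of the new instance is a solution of the old one with $x_u=0$. So the correct operation on a forced vertex always lowers the potential. A forced vertex lies in the support of $x^*$.

Suppose that $C_w\not\subseteq P_w$ for some $w$. Since $C_w$ is connected, it contains a vertex of $N(P_w)$. Merging this vertex into $w$ is correct and increases $\lambda_w$. If $\tau$ increases, the potential drops. Otherwise the inequality of Claim~\ref{cl:lp} is now strict, so some vertex is forced, and we apply its correct operation. Thus at most two operations lower the potential by at least $1/2$.
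\end{proof}

The trial guesses the length of the sequence, and then guesses each operation among $O(k^3)$ possibilities. It follows the sequence of Claim~\ref{cl:ops} with probability $k^{-O(k)}$.

\begin{proof}[Proof of Lemma~\ref{lem:multicut}]
After the steps above, create a Boolean variable $y_{v,w}$ whenever $v\in P_w$. Add the following clauses over these variables:
\begin{itemize}[noitemsep]
\item $\neg y_{u,w}\vee\neg y_{v,w'}$ for each edge $uv$ and terminals $w\ne w'$;
\item $\neg y_{u,w}\vee\neg y_{v,w}$ for each pair $(u,v)$ and terminal $w$;
\item $\bigvee_{w:\,v\in P_w}y_{v,w}$ for each vertex $v$.
\end{itemize}
By Claim~\ref{cl:two}, every clause has at most two literals. A vertex whose own clause is empty must be in $S$, and we delete it first. Repeat every clause $k+1$ times, except the third-type clauses of deletable vertices. Apply Theorem~\ref{thm:2sat} with the remaining budget.

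If all guesses were right, then setting $y_{v,w}$ true exactly when $v\in C_w$ violates only the clauses of the vertices in $S$. So the algorithm finds an assignment within the budget. Delete the vertices whose clauses this assignment violates, and label each other vertex $v$ with some $w$ for which $y_{v,w}$ is true. Labels agree along edges and differ on pairs. So the deleted vertices form a multicut.
\end{proof}

\subsection{Directed Subset Feedback Vertex Set}

The algorithm of \cite{CCHM15} may remove the shadow of the whole solution up to $k$ times. We remove only the shadow of a small part of the solution, and then find as many solution vertices as this part has.

\begin{lemma}\label{lem:dfvs}
The compression version of Subset DFVS has a trial.
\end{lemma}
\begin{proof}
Call a cycle \emph{bad} if it has a special edge. Every bad cycle meets $W$. While there is a bad cycle, we perform the step below, at most $k$ times in all. We show that, for some $\ell\ge1$, the step finds at least $\ell$ vertices of one minimum solution with probability $(k+1)^{-O(\ell)}$. We delete these vertices and continue. By induction on the size of a minimum solution, the trial succeeds with probability $k^{-O(k)}$.

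Strongly connected components are independent subproblems. So we let $G$ be one that contains a bad cycle, and restrict $W$ to it.

\emph{Choosing a part of the solution.}
Say that a set $L$ \emph{guards} $w\in W$ if $G-L$ has no walk from $w$ to $W$ that uses a special edge. Every solution $S$ guards some $w$. To see this, choose $w$ in the last strongly connected component of $G-S$ that meets $W$, in a topological order. Every walk from $w$ to $W$ in $G-S$ stays in this component, which contains no special edge.

Choose a minimum solution $S$, a vertex $w\in W$ and a set $L\subseteq S$ guarding $w$, so that $\ell=|L|$ is as small as possible. Since $G$ is strongly connected and has a special edge, $\ell\ge1$.

Guess $w$ and $\ell$, and apply Theorem~\ref{thm:shadow} with parameter $\ell$. Let $L'$ be the set that it provides for $L$. Every walk that ends in $W$ and avoids $L'$ also avoids $L$. So $L'$ guards $w$, and $(S\setminus L)\cup L'$ is a minimum solution. We may therefore assume that $L=L'$. With probability $(k+1)^{-O(\ell)}$, the sampled set $Z$ is disjoint from $L\cup W$, and every vertex outside $Z\cup L$ reaches $W$ in $G-L$.

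\emph{A graph with two layers.}
The following construction is a variant of the one used for critical vertices in \cite{CCHM15}. Let $H$ have two copies $v_0,v_1$ of each vertex $v$, which are deletable if $v$ is, and a sink $t$. An edge $(u,v)$ gives $(u_0,v_1)$ if it is special and $(u_0,v_0)$ otherwise. If $u\in Z$, it also gives $(u_1,v_1)$. Every vertex $u\notin Z$ gives an edge $(u_1,t)$.

A path from $w_0$ to $t$ that avoids both copies of $L$ would give a walk in $G-L$ from $w$, through a special edge, to a vertex outside $Z\cup L$. This walk could be continued to $W$. So no such path exists. Let $R$ be the set of vertices reachable from $w_0$ after both copies of $L$ are removed, and put
\[
A=\{v\in L: v_1\in N_H(R)\},\qquad B=\{v\in L\setminus A: v_0\in N_H(R)\}.
\]

\emph{Finding $A$.}
Apply Theorem~\ref{thm:imp} to $H$, $w_0$ and $t$, with parameter $2\ell$. One listed separator leaves all of $R$ reachable. For $v\in A$, the vertex $v_1$ has an edge from $R$ and an edge to $t$, so it belongs to this separator. We guess the separator and a subset of it, and obtain $A$ with probability $2^{-O(\ell)}$.

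\emph{Replacing $B$.}
Delete both copies of $A$ from $H$, and make layer $1$ undeletable. Now the copies of $B$ in layer $0$ separate $w_0$ from $t$ and leave exactly $R$ reachable. Apply Theorem~\ref{thm:imp} with parameter $\ell$, and guess a listed separator. With probability at least $4^{-\ell}$, we obtain a set $B'$ with $|B'|\le|B|$ whose copies in layer $0$ separate $w_0$ from $t$ and leave $R$ reachable. The step outputs $A\cup B'$.

We claim that $S'=(S\setminus B)\cup B'$ is a solution. A bad cycle that avoids $S'$ avoids $A\cup B'$ and contains some $v\in B\setminus B'$. Since $v_0\in N_H(R)$, the vertex $v_0$ is still reachable from $w_0$. Follow the cycle from $v_0$ in layer $0$, and move to layer $1$ along the first special edge. Continue to the first vertex outside $Z$, which is $v$ at the latest, and then go to $t$. This contradicts the choice of $B'$.

So $S'$ is a minimum solution, and it contains $A\cup B'$. Moreover, $A\cup B'$ guards $w$. Indeed, since $W\cap Z=\emptyset$, a walk from $w$ to $W$ with a special edge gives a walk from $w_0$ to $t$ in the same manner. The choice of $\ell$ yields $|A\cup B'|\ge\ell$, as required. The step takes $k^{O(k)}\ot(m)$ time.
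\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For Directed Multiway Cut, repeat the trial of Lemma~\ref{lem:dmc} $k^{O(k)}\log m$ times. For the other two problems, the same number of trials from Lemmas~\ref{lem:multicut} and~\ref{lem:dfvs} solves a compression instance w.h.p. Run the reduction of Lemma~\ref{lem:compress}, and stop it if the number of instances exceeds four times its expected bound. If a solution exists, this finds one with probability at least $1/2$. We repeat it $O(\log m)$ times. Every output is checked before it is returned, and the total time is $k^{O(k)}\ot(m)$. \qed

\section{Open Problems}
\begin{enumerate}[noitemsep]
\item Can the three problems be solved deterministically in $f(k)\cdot\ot(m)$ time? Both our local algorithm and our choice of seeds rely on randomness.
\item Can the logarithmic factors be removed?
\item Is there a $2^{O(k)}\ot(m)$-time algorithm for Multicut or for Directed Multiway Cut?
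\item Is near-linear time possible for weighted Multicut and weighted Subset DFVS? Pushing a cut does not preserve its weight, so our approach does not apply to them.
\end{enumerate}

\end{document}
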